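# Optimal discrepancy for polytopes and for balls in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smirnov recently proved that triangles in the plane have combinatorial discrepancy $O(n^{1/4})$. We prove the optimal bound $O(n^{1/2-1/(2d)})$ for simplices, and for all polyhedral sets of bounded complexity, in every dimension $d\ge2$. For Boolean combinations of $k$ halfspaces we find the exact order in both $n$ and $k$. We also prove that the bound fails for curved sets: discs have discrepancy $\Theta(n^{1/4}\sqrt{\log n})$, and balls in $\mathbb R^d$ have discrepancy $\Theta(n^{1/2-1/(2d)}\sqrt{\log n})$. This determines the order of the discrepancy of the similar copies of any compact semialgebraic body.

## 1. Introduction

For a finite set $X$ and a family $\mathcal R$ of sets, called ranges, let
$$\operatorname{disc}(X,\mathcal R)=\min_{\chi:X\to\{\pm1\}}\ \max_{R\in\mathcal R}\Big|\sum_{p\in X\cap R}\chi(p)\Big|.$$
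Let $\operatorname{disc}(n,\mathcal R)$ be the maximum of this over $n$-point sets $X$. The primal shatter function $\pi_{\mathcal R}(m)$ is the largest number of traces of $\mathcal R$ on $m$ points. The dual shatter function $\pi^*_{\mathcal R}(m)$ is the largest number of cells in the Venn diagram of $m$ ranges. Throughout,
$$\alpha=\frac12-\frac1{2d}.$$

### Previous results

Halfspaces in $\mathbb R^d$ have discrepancy $\Theta(n^\alpha)$. The lower bound is due to Alexander [1]. The upper bound is due to Matoušek [9], and holds whenever $\pi_{\mathcal R}(m)=O(m^d)$.

Simplices, rotated boxes and balls have larger primal shatter functions, but they satisfy $\pi^*_{\mathcal R}(m)=O(m^d)$. Under this condition, the method of Matoušek, Welzl and Wernisch [12] (see [11, Ch. 5]) gives
$$\operatorname{disc}(n,\mathcal R)=O(n^\alpha\sqrt{\log n}).\tag{1}$$
The bound (1) is attained by certain abstract set systems [2, 10].

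Smirnov [14] removed the logarithm for triangles in the plane. He deduced this from an $O(n^{1/4})$ bound for halfplanes that holds on all prefixes of an ordered point set. To my knowledge, the gap between $n^\alpha$ and (1) has remained open for simplices and rotated boxes when $d\ge3$, and for balls when $d\ge2$.

### New results

Let $\mathcal R_k$ be the family of all Boolean combinations of $k$ members of $\mathcal R$. When $\mathcal R$ is the family of halfspaces in $\mathbb R^d$, write $\mathcal P_k$ for $\mathcal R_k$. It contains every convex polytope with at most $k$ facets.

**Theorem 1.** Let $d\ge2$.

(a) For every sequence $p_1,\dots,p_n\in\mathbb R^d$ there are signs $\chi_1,\dots,\chi_n$ such that
$$\Big|\sum_{i\le j,\ p_i\in S}\chi_i\Big|\le C_d\,k^{(d+1)/2}\,n^\alpha\qquad\text{for all }k\ge1,\ S\in\mathcal P_k,\ j\le n.$$

(b) For all $n,k\ge1$,
$$\operatorname{disc}(n,\mathcal P_k)=\Theta_d\big(\min\{n,\ k^{(d+1)/2}n^\alpha\}\big).$$

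In particular, simplices and rotated boxes in $\mathbb R^d$ have discrepancy $\Theta(n^\alpha)$. Both main theorems of [14] are contained in the case $d=2$, $k\le3$. For fixed $k$, the upper bound needs no geometry.

**Theorem 2.** Let $d>1$, and suppose that $\pi_{\mathcal R}(m)\le\kappa m^d$ and $\pi^*_{\mathcal R}(m)\le\kappa m^d$ for all $m\ge1$. Then Theorem 1(a) holds for $\mathcal R_k$, with the bound $C(d,\kappa,k)\,n^\alpha$.

This covers, for example, Boolean combinations of halfspaces and unit balls. Balls of arbitrary radius behave differently. For $A\subset\mathbb R^d$, let $\operatorname{Sim}(A)$ be the family of images of $A$ under compositions of rotations, dilations and translations.

**Theorem 3.** Let $d\ge2$, and let $A\subset\mathbb R^d$ be a nonempty compact semialgebraic set that is the closure of its interior. Then
$$\operatorname{disc}(n,\operatorname{Sim}(A))=\begin{cases}\Theta_A(n^\alpha)&\text{if $A$ is a finite union of convex polytopes},\\[2pt] \Theta_A(n^\alpha\sqrt{\log n})&\text{otherwise}.\end{cases}$$
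In particular, discs in the plane have discrepancy $\Theta(n^{1/4}\sqrt{\log n})$.

An *$\varepsilon$-approximation* of a finite set $Y$ is a nonempty subset that reproduces, up to $\varepsilon$, the fraction of $Y$ lying in each range.

**Corollary 4.** Let $d\ge2$.

(a) For every Borel probability measure $\mu$ on $\mathbb R^d$ and every $n$, there are points $x_1,\dots,x_n$ such that
$$|\#\{i:x_i\in S\}-n\mu(S)|\le C_dk^{(d+1)/2}n^\alpha\qquad\text{for all $k$ and all $S\in\mathcal P_k$}.$$

(b) As $\varepsilon\to0$, the worst-case size of a smallest $\varepsilon$-approximation for balls in $\mathbb R^d$ is $\Theta_d\big((\varepsilon^{-2}\log(1/\varepsilon))^{d/(d+1)}\big)$.

Part (a) removes the factor $\sqrt{\log n}$ from Beck's upper bound [3] for the Lebesgue discrepancy of rotated boxes, in every dimension. We make no claim about the Lebesgue discrepancy of balls.

### Methods and credit

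For the upper bound, take a matching with low crossing number. The edges crossed by a polytope can be sorted by facet. Each facet involves only the $O(n^{1-1/d})$ edges crossed by its hyperplane. The key observation, Lemma 6, is that at this scale there are essentially only $O(n)$ different facets, however many parameters describe them. We then use chaining as in [9], together with the Fisher-information partial colouring of [14, 15].

For the lower bounds, we show by counting that small discrepancy forces exponentially many subsets of a grid to have nearly equal counts in all ranges. A Gaussian argument then separates two of these subsets. Curved boundaries supply about $n^{1+1/d}$ weakly correlated ranges, and this produces the factor $\sqrt{\log n}$. Lemma 9 is in the tradition of Beck's Fourier method [3]. Test functions with small $L^1$ norm and nearly linear response, as in Lemma 10(b), also appear in Wengiel's work on Tusnády's problem [16], with a different construction.

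## 2. Tools

We write $y(S)=\sum_{p\in S}y_p$ and $\mathcal E(\psi)=\int\|\nabla\psi\|^2$, where $\|\cdot\|$ is the Euclidean norm. A family of sets is *$\delta$-separated* if any two of its members differ in more than $\delta$ elements. We use the following known results.

**(T1) Packing** ([7], [11, §5.3]). If $\pi_{\mathcal R}(m)\le\kappa m^d$, then a $\delta$-separated family of traces on $n$ points has at most $C(d,\kappa)(1+n/\delta)^d$ members. For $0<\varepsilon\le1$, an $\varepsilon s$-separated family of VC-dimension at most $V$ on $s$ points has at most $e(V+1)(2e/\varepsilon)^V$ members.

**(T2) Matchings** ([6], [11, Thm. 5.17]). If $\pi^*_{\mathcal R}(m)\le\kappa m^d$ with $d>1$, then any $n$ points contain $\lfloor n/2\rfloor$ disjoint pairs such that each range crosses at most $C(d,\kappa)n^{1-1/d}$ of them. A range *crosses* a pair if it contains exactly one of its two points.

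**(T3) Sign patterns** ([13]). Any $s\ge1$ real polynomials of degree at most $D$ in $v$ variables have at most $(C_Ds)^v$ sign patterns.

**(T4) Slabs** ([14, §2]). Let $K=\{z\in\mathbb R^m:|\langle u_i,z\rangle|\le r_i\ \forall i\}$ be bounded, where the $u_i$ are finitely many unit vectors and $r_i>0$. Then there is $\psi\in C_c^\infty$ supported in $K$ with $\int\psi^2=1$ and
$$\mathcal E(\psi)\le \frac m4+C\sum_ir_i^{-2}e^{-r_i^2/32}.$$

**(T5) Partial colouring** ([15]; see [14, §4]). Let $K$ be convex and symmetric, and let $\psi\in C_c^\infty$ be supported in $K$ with $\int\psi^2=1$. For any vectors $w_1,\dots,w_n$ there is $\chi\in\{-1,0,1\}^n$ such that $\sum_{i\le j}\chi_iw_i\in2K$ for all $j$, and the number of zeros of $\chi$ is at most $\sum_i\big(\int\langle\nabla\psi,w_i\rangle^2\big)^{1/2}$.

**(T6) Sudakov's inequality and its dual** ([8, §3.3]). Let $g$ be a standard Gaussian vector in a Euclidean space. If the points of a finite set $T$ are at pairwise distance at least $\delta$, then $\mathbb E\max_{y\in T}\langle y,g\rangle\ge c\delta\sqrt{\log|T|}$. For any norm $\|\cdot\|_*$, the Euclidean unit ball can be covered by at most $\exp(C(\mathbb E\|g\|_*/\delta)^2)$ balls of $\|\cdot\|_*$-radius $\delta$.

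**(T7) Remez inequality** ([5]). If $P$ is a polynomial of degree at most $2$ and $W\subset[0,1]^{d-1}$ has measure $|W|>0$, then $\max_{[0,1]^{d-1}}|P|\le C_d|W|^{-2}\sup_W|P|$.

## 3. Upper bounds

In this section $\mathcal R$ satisfies the hypotheses of Theorem 2, as halfspaces do. Constants depend only on $d$ and $\kappa$. Repeated points of a sequence are treated as distinct elements, which preserves both shatter bounds.

Let $M$ be a finite set of disjoint ordered pairs $e=(p_e,q_e)$. For a set $S$, define its *jump vector* $J_S\in\{-1,0,1\}^M$ by
$$J_S(e)=\mathbf 1_S(p_e)-\mathbf 1_S(q_e).$$
Let $\operatorname{cr}(S)\subset M$ be the support of $J_S$.

### 3.1. Splitting a jump vector

**Lemma 5.** For each $k$ there is a family $\mathcal G_k$ of subsets of $M$ with the following properties.

1. Every $G\in\mathcal G_k$ is contained in $\operatorname{cr}(R)$ for some $R\in\mathcal R$.
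2. For every $S\in\mathcal R_k$ we have $J_S=\sum_{i=1}^k(\mathbf 1_{G_i^+}-\mathbf 1_{G_i^-})$ with $G_i^\pm\in\mathcal G_k$.
3. The VC-dimension of $\mathcal G_k$ is at most an integer $V_k\ge k$ that depends only on $k,d,\kappa$. For halfspaces one can take $V_k=C_dk^{d-1}$.

*Proof.* **General ranges.** Let $\mathbf 1_S=f(\mathbf 1_{R_1},\dots,\mathbf 1_{R_k})$. Put
$$f_i(e)=f\big(\mathbf 1_{R_1}(p_e),\dots,\mathbf 1_{R_i}(p_e),\mathbf 1_{R_{i+1}}(q_e),\dots,\mathbf 1_{R_k}(q_e)\big)$$
and $G_i^\pm=\{e:f_i(e)-f_{i-1}(e)=\pm1\}$. Let $\mathcal G_k$ consist of all sets obtained in this way. We have $G_i^\pm\subset\operatorname{cr}(R_i)$ and $J_S=f_k-f_0$, which gives properties 1 and 2. On any $s$ pairs, $\mathcal G_k$ has at most $2k\,2^{2^k}(\kappa(2s)^d)^k$ traces. This is less than $2^s$ for large $s$, which gives property 3.

**Halfspaces.** Here we use a different family. Call nonconstant affine functions $g_1,\dots,g_k$ *generic* if their zero sets are distinct, none vanishes at an endpoint of a pair, and no two vanish at the same point of a segment $[p_e,q_e]$.

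Take a generic tuple and a function $F:\{\pm1\}^{k-1}\to\{-1,0,1\}$. Let $G$ be the set of pairs $e$ whose segment meets $\{g_1=0\}$ at a point $z_e$ satisfying
$$\operatorname{sgn}g_1(p_e)\cdot F\big(\operatorname{sgn}g_2(z_e),\dots,\operatorname{sgn}g_k(z_e)\big)=1.$$
Let $\mathcal G_k$ consist of all such sets $G$. Property 1 is clear.

For property 2, perturb the halfspaces defining $S$ without changing their traces on the endpoints. We may then assume that $\mathbf 1_S=f(\operatorname{sgn}g_1,\dots,\operatorname{sgn}g_k)$ off the hyperplanes, for a generic tuple. Now $J_S(e)$ is the sum of the jumps of $\mathbf 1_S$ along the segment from $q_e$ to $p_e$. The pairs with jump $\pm1$ at the first hyperplane form a set $G$ as above, with $F=\pm(f(1,\cdot)-f(-1,\cdot))$. The same holds for the other hyperplanes after relabelling.

For property 3, we count traces on $s=Bk^{d-1}$ pairs, where $B=B(d)$ is a large integer. Note that
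$$z_e=\frac{g_1(p_e)\,q_e-g_1(q_e)\,p_e}{g_1(p_e)-g_1(q_e)}.$$

Suppose $d\ge3$. The signs of all $g_1(p_e)$, $g_1(q_e)$ and $g_i(z_e)$ are determined by the signs of $(k+1)s$ polynomials of degree at most $2$ in the $k(d+1)$ coefficients of the tuple. Once these signs are fixed, at most $k^{d-1}$ values of $F$ matter, because $k-1$ hyperplanes cut $\{g_1=0\}$ into at most $k^{d-1}$ open cells. By (T3), the number of traces is at most
$$(Cks)^{k(d+1)}\,3^{k^{d-1}}.$$
Since $k\log k\le k^{d-1}$, this is less than $2^s$ for large $B$, uniformly in $k$.

Suppose $d=2$. List the pairs that cross the line $\{g_1=0\}$ in the order of the points $z_e$ along it, breaking ties by a fixed order on $M$. This list and the signs of the $g_1(p_e)$ are determined by the signs of $O(s^2)$ polynomials of bounded degree in the three coefficients of $g_1$. So they have $O(s^6)$ possibilities. Along the list, the value of $F$ changes at most $k-1$ times. The number of traces is therefore at most
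$$Cs^6\binom{s+k}{k}3^k\le C(Bk)^6\big(3e(B+1)\big)^k.$$
This is less than $2^{Bk}$ for large $B$, uniformly in $k$. ∎

### 3.2. The packing estimate

Now let $M$ be the matching given by (T2) on a set of $n\ge2$ points. Write its crossing bound as $t=Cn^{1-1/d}$, with $C\ge1$.

**Lemma 6.** For $i\ge1$, every $4^{-i}t$-separated subfamily of $\mathcal G_k$ has at most $n\,e^{C_1iV_k}$ members.

*Proof.* Put $\varepsilon=4^{-i}$. Let $\mathcal N$ be a maximal $(\varepsilon t/4)$-separated family of traces of $\mathcal R$ on the $n$ points. By (T1),
$$|\mathcal N|\le C\big(1+4n/(\varepsilon t)\big)^d\le Cn\varepsilon^{-d}.$$

For each $G$ in the given subfamily, choose $R$ with $G\subset\operatorname{cr}(R)$. Assign $G$ to some $R_0\in\mathcal N$ that differs from $R$ in at most $\varepsilon t/4$ points. Since the pairs are disjoint, $|G\setminus\operatorname{cr}(R_0)|\le\varepsilon t/4$.

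Hence the sets assigned to one $R_0$ remain $(\varepsilon t/2)$-separated after restriction to $\operatorname{cr}(R_0)$, which has at most $t$ elements. By the second part of (T1), there are at most $e(V_k+1)(4e/\varepsilon)^{V_k}$ of them. Multiply the two bounds. ∎

**Lemma 7.** There are a symmetric convex body $K\subset\mathbb R^M$ and $\psi\in C_c^\infty$ supported in $K$ such that $\int\psi^2=1$, $\mathcal E(\psi)\le Cn$, and
$$|\langle J_S,z\rangle|\le Ck\sqrt{V_k}\,n^\alpha\qquad\text{for all }z\in K,\ k\ge1,\ S\in\mathcal R_k.$$

*Proof.* Choose $I$ with $4^{-I}t<1$. For $k\le n$, put $\mathcal N_{k,0}=\{\varnothing\}$. For $1\le i\le I$, let $\mathcal N_{k,i}$ be a maximal $4^{-i}t$-separated subfamily of $\mathcal G_k$. Then $\mathcal N_{k,I}=\mathcal G_k$.

Every $G\in\mathcal N_{k,i}$ has a parent $G'\in\mathcal N_{k,i-1}$ with $|G\triangle G'|\le4^{1-i}t$. For $i=1$ this holds because $|G|\le t$, and for $i>1$ it holds by maximality. The increment $u=\mathbf 1_G-\mathbf 1_{G'}$ satisfies $\|u\|\le2^{1-i}\sqrt t$.

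Define $K$ by the constraints $|z_e|\le1$ for $e\in M$, together with
$$|\langle u,z\rangle|\le r_{k,i}\|u\|,\qquad r_{k,i}^2=32(C_1+1)\,iV_k,$$
for all nonzero increments $u$. By (T4) and Lemma 6, there is a normalized $\psi$ supported in $K$ with
$$\mathcal E(\psi)\le Cn+Cn\sum_{k,i\ge1}e^{-iV_k}\le Cn.$$
Here we used $V_k\ge k$.

For $z\in K$, $k\le n$ and $G\in\mathcal G_k$, summing along the chain of parents gives
$$|z(G)|\le\sum_ir_{k,i}\,2^{1-i}\sqrt t\le C\sqrt{V_k}\,n^\alpha.$$
Property 2 of Lemma 5 now proves the claim for $k\le n$. For $k>n$, use $|\langle J_S,z\rangle|\le n<k$. ∎

### 3.3. Proof of Theorems 1(a) and 2

Let $X_0=X$ be the given $n$ points. While $|X_j|\ge2$, take a matching $M_j$ on $X_j$ from (T2), and delete the points $p_e$, $e\in M_j$, to obtain $X_{j+1}$. For these $j$ we have $|X_j|=\lceil n2^{-j}\rceil\le2n2^{-j}$.

Declaring $q_e$ the parent of $p_e$ makes $X$ a tree, rooted at the last remaining point $o$. Let $D_e$ consist of $p_e$ and its descendants. Along a path to the root, the indices of the matchings strictly increase. So the sets $D_e$, $e\in M_j$, are disjoint. If $e\in M_j$, then $p_e$ has at most one child from each earlier matching and no other children, so $|D_e|\le2^j$ by induction. Telescoping $\mathbf 1_S$ along paths to the root gives, for every $x\in\mathbb R^X$,
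$$x(S)=\mathbf 1_S(o)\,x(X)+\sum_j\sum_{e\in M_j}J_S(e)\,x(D_e).\tag{2}$$

Let $K_j,\psi_j$ be given by Lemma 7 for $M_j$. Fix a smooth $\psi_*$ supported in $[-1,1]$ with $\int\psi_*^2=1$. Put
$$K=[-1,1]\times\prod_jK_j,\qquad\psi=\psi_*\otimes\bigotimes_j\psi_j,\qquad w_p=\Big(1,\ \big(2^{-j\alpha/2}\,\mathbf 1_{D_e}(p)\big)_{j,\ e\in M_j}\Big).$$
The vector $w_p$ has at most one nonzero coordinate in each factor. In $\int\langle\nabla\psi,w_p\rangle^2$, the cross terms between different factors vanish, because $\int\psi_j\,\partial_e\psi_j=0$. Therefore
$$\sum_{p\in X}\int\langle\nabla\psi,w_p\rangle^2\le n\,\mathcal E(\psi_*)+\sum_j2^{-j\alpha}\,2^j\,\mathcal E(\psi_j)\le C_2n.$$

Apply (T5) to the vectors $w_p/(2\sqrt{C_2})$, in the given order. By Cauchy–Schwarz, the resulting $\chi$ has at most $n/2$ zeros. Let $x$ agree with $\chi$ on a prefix and vanish elsewhere. Then $\sum_px_pw_p\in4\sqrt{C_2}\,K$, so
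$$|x(X)|\le C,\qquad(x(D_e))_{e\in M_j}\in C\,2^{j\alpha/2}K_j.$$
By (2) and Lemma 7, for all $k$ and all $S\in\mathcal R_k$,
$$|x(S)|\le C+Ck\sqrt{V_k}\sum_j2^{j\alpha/2}(n2^{-j})^\alpha\le Ck\sqrt{V_k}\,n^\alpha.$$

Repeat on the uncoloured points, in the induced order, until all points are coloured. Round $r\ge0$ involves at most $n2^{-r}$ points, and a prefix of $X$ induces a prefix of these points. The bounds form a geometric series with sum $O(k\sqrt{V_k}\,n^\alpha)$. This proves Theorem 2. For halfspaces, $k\sqrt{V_k}=O(k^{(d+1)/2})$, which proves Theorem 1(a). ∎

## 4. Three lemmas for lower bounds

Let $n$ be large and put $N_0=(2n)^{1/d}$. An integer $h=h(d)$ is chosen in Lemma 8. Let $N\in[N_0,2N_0]$ be a multiple of $h$, and put
$$\Gamma=\{1,\dots,N\}^d,\qquad m=N^d\in[2n,\,2^{d+1}n].$$

Write points as $x=(x',x_d)$. Cut each column $\{x'\}\times\{1,\dots,N\}$ into *blocks* of $h$ consecutive points. Let $E\subset\mathbb R^\Gamma$ be the space of vectors with sum zero on every block, and let $\Pi$ be the orthogonal projection onto $E$.

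For any set $S$, the vector $\Pi\mathbf 1_S$ has entries in $[-1,1]$ and vanishes on the blocks that $S$ does not split. A set of the form $\{x_d\le F(x')\}$ splits at most one block in each column.

**Lemma 8.** There are $h$ and $\beta>0$, depending only on $d$, with the following property. Suppose that every $n$-point subset of $\Gamma$ has discrepancy at most $H$ for a family $\mathcal R$. Then there is $T\subset E\cap\{-1,0,1\}^\Gamma$ such that
$$0\in T,\qquad|T|\ge e^{\beta m},\qquad\|y-y'\|^2\ge\beta m\quad\text{for distinct }y,y'\in T,\tag{3}$$
and
$$|y(R)-y'(R)|\le2H\qquad\text{for all }y,y'\in T,\ R\in\mathcal R.\tag{4}$$

*Proof.* For each $n$-point set $Y\subset\Gamma$, let $Y^*$ be a smaller colour class of an optimal colouring. Then $|Y^*|\le n/2$ and $\big||Y\cap R|-2|Y^*\cap R|\big|\le H$ for all $R$. So two sets with the same $Y^*$ have counts within $2H$ of each other in every range.

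For $i\le n$, the ratio $\binom mi/\binom m{i-1}=(m-i+1)/i$ is at least $1$. For $i\le3n/4$ it is at least $5/3$. Hence some $Y^*$ is shared by at least
$$\frac{\binom mn}{(n+1)\binom m{\lfloor n/2\rfloor}}\ge\frac{(5/3)^{n/4-1}}{n+1}\ge e^{3\beta_0m}$$
sets $Y$, where $\beta_0=\beta_0(d)>0$.

Choose $h$ with $(h+1)^{1/h}\le e^{\beta_0}$. There are at most $(h+1)^{m/h}$ possible vectors of block counts. So at least $e^{2\beta_0m}$ of our sets have the same number of points in each block.

Choose $0<\beta\le\beta_0$ so small that Hamming balls of radius $\beta m$ in $\{0,1\}^m$ have at most $e^{\beta_0m}$ elements. Greedily select at least $e^{\beta_0m}$ of the remaining sets, at pairwise distances greater than $\beta m$. Let $Y_0$ be one of them, and let $T$ consist of the vectors $\mathbf 1_Y-\mathbf 1_{Y_0}$ for the selected sets $Y$. ∎

**Lemma 9.** Let $y:\mathbb Z^d\to\mathbb R$ be finitely supported with sum zero, and let $F:\mathbb Z^{d-1}\to\mathbb R$ be arbitrary. Then
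$$\int_{[0,1]^{d-1}}\int_{\mathbb R}y\big(\{x:x_d\le F(x')+\langle b,x'\rangle+t\}\big)^2\,dt\,db\ \ge\ c_d\|y\|^2.$$

*Proof.* For fixed $b$, the quantity being squared is a compactly supported step function of $t$. It has a jump $y_x$ at $t_x=x_d-F(x')-\langle b,x'\rangle$ for each $x$. Its Fourier transform at $\tau\ne0$ is $(2\pi i\tau)^{-1}\sum_xy_xe^{-2\pi i\tau t_x}$.

Apply Plancherel's theorem and keep only $\tau\in[1,2]$. Then substitute $\xi=\tau b$ and keep only $\xi\in[0,1]^{d-1}$. The integral is at least
$$\frac{2^{1-d}}{16\pi^2}\int_1^2\int_{[0,1]^{d-1}}\Big|\sum_{x'}e^{2\pi i\langle\xi,x'\rangle}\,e^{2\pi i\tau F(x')}\sum_{x_d}y_xe^{-2\pi i\tau x_d}\Big|^2d\xi\,d\tau.$$
By Parseval's identity, first in $\xi$ and then in $\tau$, the double integral equals $\|y\|^2$. ∎

**Lemma 10.** Let $T\subset E\cap\{-1,0,1\}^\Gamma$ satisfy (3). Let $v$ be a random vector with finitely many values in $E$, such that $\|v\|\le1$ and, for some $\sigma>0$,
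$$\mathbb E\langle v,y\rangle^2\ge\frac\sigma m\|y\|^2\qquad\text{for all }y\in E.\tag{5}$$

(a) There are $y,y'\in T$ with $\mathbb E|\langle v,y-y'\rangle|\ge c(\beta,\sigma)>0$.

(b) Let $v'$ be an independent copy of $v$. Suppose that $\mathbb E|\langle v,v'\rangle|^s\le1/(mD)$ for an integer $s\ge2$ and some $D\ge D_0(\beta,\sigma,s)$. Then
$$\Lambda:=\max_{y\in T}\max_v|\langle v,y\rangle|\ \ge\ c(\beta,\sigma,s)\sqrt{\log D}.$$

*Proof.* Let $g$ be a standard Gaussian vector in $E$, independent of $v$.

(a) Consider the norm $\|y\|_*=(\mathbb E_v\langle v,y\rangle^4)^{1/4}$ on $E$. By Jensen's inequality, $\mathbb E\|g\|_*\le3^{1/4}$. The set $T$ lies in the Euclidean ball of radius $\sqrt m$. By the dual inequality in (T6), it can be covered by fewer than $e^{\beta m}$ balls of $\|\cdot\|_*$-radius $C(\beta)$. So two distinct points $y,y'\in T$ lie in one such ball.

The variable $Z=\langle v,y-y'\rangle$ satisfies $\|Z\|_{L^4}\le2C(\beta)$. By (3) and (5), it also satisfies $\|Z\|_{L^2}^2\ge\sigma\beta$. Hölder's inequality $\|Z\|_{L^2}^3\le\|Z\|_{L^1}\|Z\|_{L^4}^2$ completes the proof.

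(b) Constants may depend on $\beta,\sigma,s$. Put $\lambda=\sqrt{\log D}\ge1$. Let $\gamma$ denote both the standard Gaussian measure on $\mathbb R$ and its density.

*Step 1: a test function.* For a polynomial $P(t)=\sum_{i<s}b_i(t/\lambda)^i$, we have
$$\Big|\int tP(t)\,d\gamma\Big|\le\frac C\lambda\sum_i|b_i|\le\frac C{\lambda^2}\int_{-\lambda}^\lambda|P(t)|\,dt.$$
The first inequality holds because the constant term contributes nothing. The second follows from the equivalence of norms on polynomials of degree less than $s$ on $[-1,1]$.

By the Hahn–Banach theorem, there is a function $f$ supported in $[-\lambda,\lambda]$ such that $|f|\le C\lambda^{-2}$ and $\int fP\,dt=\int tP\,d\gamma$ for all such $P$. Put $\varphi=f/\gamma$ and $\eta(t)=\varphi(t)-t$. Then $\eta$ is orthogonal in $L^2(\gamma)$ to all polynomials of degree less than $s$. Moreover,
$$\int|\varphi|\,d\gamma\le\frac C\lambda,\qquad\int\eta^2\,d\gamma\le Ce^{\lambda^2/2}=C\sqrt D.\tag{6}$$

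Let $a_i$ be the coefficients of $\eta$ in the orthonormal Hermite basis. If $Z,Z'$ are jointly Gaussian standard variables with correlation $\rho$, then
$$|\mathbb E\,\eta(Z)\eta(Z')|=\Big|\sum_{i\ge s}a_i^2\rho^i\Big|\le C\sqrt D\,|\rho|^s.\tag{7}$$

*Step 2: its response is nearly linear.* Let $\Sigma=\mathbb E\,vv^{\mathsf T}$, acting on $E$. Let $\zeta$ be an independent standard Gaussian variable, and put
$$Z=\langle v,g\rangle+\sqrt{1-\|v\|^2}\;\zeta,\qquad w(g)=\mathbb E_{v,\zeta}[\varphi(Z)\,v].$$
Since $\mathbb E_{v,\zeta}[Zv]=\Sigma g$, we have $w(g)-\Sigma g=\mathbb E_{v,\zeta}[\eta(Z)v]$.

Define $Z'$ using the same $g$ and an independent copy $(v',\zeta')$. Given $v$ and $v'$, the variables $Z,Z'$ are jointly Gaussian and standard, with correlation $\langle v,v'\rangle$. By (7),
$$\mathbb E\|w(g)-\Sigma g\|^2=\mathbb E\big[\langle v,v'\rangle\,\eta(Z)\eta(Z')\big]\le C\sqrt D\;\mathbb E|\langle v,v'\rangle|^s\le\frac C{m\sqrt D}.\tag{8}$$

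*Step 3: comparison.* For every $y\in T$,
$$\langle y,\Sigma g\rangle\le\Lambda\,\mathbb E_{v,\zeta}|\varphi(Z)|+\sqrt m\,\|w(g)-\Sigma g\|.$$
So (6) and (8) give
$$\mathbb E\max_{y\in T}\langle\Sigma y,g\rangle\le C\Lambda/\lambda+CD^{-1/4}.$$
By (3) and (5), the points $\Sigma y$, $y\in T$, are at pairwise distance at least $(\sigma/m)\sqrt{\beta m}$. By Sudakov's inequality, the left side is at least $c\sigma\beta$. For large $D$, it follows that $\Lambda\ge c\lambda$. ∎

## 5. Proof of Theorem 1(b)

The upper bound follows from Theorem 1(a) and the trivial bound $n$. For bounded $n$ the lower bound is trivial, because a halfspace can cut off a single point. So let $n$ be large, and put
$$H=\operatorname{disc}(n,\mathcal P_k),\qquad r=\min\Big\{\Big\lceil\frac k{d+1}\Big\rceil,\Big\lfloor\frac{N_0}h\Big\rfloor\Big\},\qquad\ell=h\Big\lceil\frac{N_0}{rh}\Big\rceil,\qquad N=r\ell.$$
Then $N\in[N_0,2N_0]$. Take $T$ from Lemma 8. Using $d(r-1)$ hyperplanes, cut $\Gamma$ into $r^d$ cubes $Q$ of side $\ell$. Each cube is a union of blocks.

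Choose $b\in[0,1]^{d-1}$ and $u\in[0,d\ell)$ uniformly and independently. Put $L_b(x)=x_d-\langle b,x'\rangle$. The values of $L_b$ on $Q$ lie in
$$I_Q=\big[\min_QL_b,\ \min_QL_b+d\ell\big).$$
Let $t_Q$ be the unique point of $u+d\ell\,\mathbb Z$ in $I_Q$. Given $b$, it is uniform in $I_Q$. Put
$$S_Q=\{x\in Q:L_b(x)\le t_Q\}.$$

All the intervals $I_Q$ lie in one half-open interval of length $rd\ell$. So the numbers $t_Q$ take at most $r$ values. Hence any union of sets $S_Q$ is the trace of a Boolean combination of at most $d(r-1)+r\le k$ halfspaces. Grouping the cubes by the sign of $(y-y')(S_Q)$ and using (4), we get
$$\sum_Q|(y-y')(S_Q)|\le4H\qquad\text{for all }y,y'\in T.\tag{9}$$

Now also choose $Q$ uniformly and independently, and put $v=\Pi\mathbf 1_{S_Q}/\sqrt{h\ell^{d-1}}$. Then $\|v\|\le1$. For $y\in E$, the function $t\mapsto y(Q\cap\{L_b\le t\})$ vanishes outside $I_Q$. Applying Lemma 9 with $F=0$ to each restriction $y|_Q$ gives
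$$\mathbb E\langle v,y\rangle^2\ge\frac1{h\ell^{d-1}r^d}\sum_Q\frac{c_d\,\|y|_Q\|^2}{d\ell}=\frac cm\|y\|^2.$$
Lemma 10(a) and (9) now give
$$H\ge c\,r^d\ell^{(d-1)/2}=c\,r^{(d+1)/2}N^{(d-1)/2}\ge c'\min\{k,n^{1/d}\}^{(d+1)/2}\,n^\alpha.$$
Since $\frac{d+1}{2d}+\alpha=1$, this is the required bound. ∎

## 6. Curved sets

For a nonzero quadratic form $q$ on $\mathbb R^{d-1}$, let $\mathcal Q_q$ be the family of sets
$$\{x:\ x_d\le a\,q(x')+\langle b,x'\rangle+t\},\qquad a>0,\ b\in\mathbb R^{d-1},\ t\in\mathbb R.\tag{10}$$
Constants in this section may depend on $q$. Fix any $N$ as in Section 4.

**Proposition 11.** For large $n$, some $n$-point subset of $\Gamma$ has discrepancy at least $c\,n^\alpha\sqrt{\log n}$ for $\mathcal Q_q$.

*Proof.* Let $H$ be the largest discrepancy of an $n$-point subset of $\Gamma$, and take $T$ from Lemma 8. Put $L=d+1+2\max_{[0,1]^{d-1}}|q|$. Choose
$$\omega=(a,b,u)\in[1,2]\times[0,1]^{d-1}\times[-L,L]$$
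uniformly, and put
$$P_\omega(z)=a\,q(z)+\langle b,z\rangle+u,\qquad R_\omega=\{x:x_d\le NP_\omega(x'/N)\},\qquad v=\frac{\Pi\mathbf 1_{R_\omega}}{\sqrt{hN^{d-1}}}.$$
Then $R_\omega\in\mathcal Q_q$ and $\|v\|\le1$.

*Second moments.* If $|u|>L$, the set $R_\omega$ contains all of $\Gamma$ or none of it, so $y(R_\omega)=0$ for $y\in E$. Apply Lemma 9 for each $a$, with $F=aq/N$ and $t=Nu$. This gives $\mathbb E\,y(R_\omega)^2\ge c\|y\|^2/N$ for $y\in E$. So (5) holds with a constant $\sigma>0$.

*Correlations.* Let $v,v'$ correspond to $\omega,\omega'$, and put $P=P_\omega-P_{\omega'}$. If both ranges split the same block in the column over $x'$, then $|P(x'/N)|\le h/N$. Therefore
$$|\langle v,v'\rangle|\le N^{1-d}\,\#\{x':|P(x'/N)|\le h/N\}.$$

The gradient of $P$ is bounded by a constant on $[0,1]^{d-1}$. So for each $x'$ counted above, the cube $x'/N+[-1/N,0]^{d-1}$ lies in
$$W=\{z\in[0,1]^{d-1}:|P(z)|\le C/N\}.$$
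Hence $|\langle v,v'\rangle|\le|W|$.

Since $q\ne0$, the functions $q,z_1,\dots,z_{d-1},1$ are linearly independent. Thus $\max_{[0,1]^{d-1}}|P|\ge c\|\omega-\omega'\|$. By (T7),
$$|\langle v,v'\rangle|\le\min\big\{1,\ C(N\|\omega-\omega'\|)^{-1/2}\big\}.$$
The vector $\omega-\omega'$ has bounded density on $\mathbb R^{d+1}$, so
$$\mathbb E|\langle v,v'\rangle|^{2d+4}\le C\int_{\mathbb R^{d+1}}\min\{1,(N\|\xi\|)^{-d-2}\}\,d\xi\le\frac C{N^{d+1}}=\frac C{mN}.$$

*Conclusion.* Lemma 10(b) applies with $s=2d+4$ and $D=cN$. It gives $\Lambda\ge c\sqrt{\log N}$. On the other hand, (4) with $y'=0$ gives $\Lambda\le2H/\sqrt{hN^{d-1}}$. Hence $H\ge cN^{(d-1)/2}\sqrt{\log N}$, as required. ∎

Call $A\subset\mathbb R^d$ *curved* if, in suitable Cartesian coordinates, it coincides near the origin with $\{x_d\le F(x')\}$, where $F(x')=q(x')+o(\|x'\|^2)$ for a nonzero quadratic form $q$. A ball is curved.

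**Proposition 12.** If $A$ is curved, then $\operatorname{disc}(n,\operatorname{Sim}(A))\ge c_A\,n^\alpha\sqrt{\log n}$ for large $n$.

*Proof.* Put $\Phi_\delta(x)=(\delta x',\delta^2x_d)$. We show that, for small $\delta>0$, the map $\Phi_\delta$ sends every trace of $\mathcal Q_q$ on $\Gamma$ to a trace of $\operatorname{Sim}(A)$ on $\Phi_\delta(\Gamma)$. Proposition 11 then gives the result. There are finitely many traces, so it suffices to treat each one for all sufficiently small $\delta$.

Take a range (10). By increasing $t$ slightly, we may assume that its boundary misses $\Gamma$. The linear map $B(x',x_d)=(x_db,-\langle b,x'\rangle)$ is skew-symmetric, so
$$\Psi(z)=a\big(e^{\delta B}z-(0,\delta^2t)\big)$$
is a similarity. For $x\in\Gamma$, the point $z=\Psi(\Phi_\delta x)$ satisfies
$$z=\big(a\delta x',\ a\delta^2(x_d-\langle b,x'\rangle-t)\big)+O(\delta^3).$$
Consequently
$$z_d-F(z')=a\delta^2\big(x_d-a\,q(x')-\langle b,x'\rangle-t\big)+o(\delta^2).$$
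So, for small $\delta$, we have $\Phi_\delta x\in\Psi^{-1}(A)$ exactly when $x$ lies in the range (10). ∎

### Proof of Theorem 3

Suppose $A$ is a finite union of convex polytopes. Then $\operatorname{Sim}(A)\subset\mathcal P_k$ for a fixed $k$, and Theorem 1 gives the upper bound. Near some boundary point, $A$ coincides with a halfspace. So large copies of $A$ realize every halfspace trace on a finite set, and Theorem 1(b) with $k=1$ gives the lower bound.

For general $A$, (T3) gives $\pi^*_{\operatorname{Sim}(A)}(m)=O(m^d)$, so (1) holds. By Proposition 12, it remains to show that if $A$ is not curved, then it is a finite union of convex polytopes.

By semialgebraic stratification [4, Ch. 9], $\partial A$ is the union of a closed semialgebraic set $Z$ of dimension at most $d-2$ and finitely many connected smooth hypersurfaces, each open in $\partial A$. Near a point of such a hypersurface, $A$ is exactly one of its two closed sides, because $A$ is the closure of its interior. If $A$ is not curved, then the second fundamental form of every one of these hypersurfaces vanishes. So each lies in a hyperplane.

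Let $U$ be an open cell of the arrangement of these hyperplanes. The set $U\setminus Z$ is connected and misses $\partial A$. So it is contained in $A$ or disjoint from $A$. Since $A$ is the closure of its interior, it is the union of the closures of the cells of the first kind. These closures are bounded, so they are convex polytopes. ∎

## 7. Proof of Corollary 4

(a) This is the standard halving argument [11, 12]. The bound is trivial for $k>n$. The family $\mathcal P_n$ has finite VC-dimension. So, by the Vapnik–Chervonenkis theorem, for some $j$ there is a sequence of $2^jn$ points whose empirical measure is within $1/n$ of $\mu$ on $\mathcal P_n$.

Given a sequence of even length $s$, colour it by Theorem 1(a). Since $\mathbb R^d\in\mathcal P_1$, changing $O(s^\alpha)$ signs makes the two colour classes equal in size. Keeping one class changes the empirical measure of each $S\in\mathcal P_k$ by $O(k^{(d+1)/2}s^{\alpha-1})$. Do this $j$ times. The errors sum to $O(k^{(d+1)/2}n^{\alpha-1})$.

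(b) The upper bound is known, and follows from (1) by halving [11, 12].

For the lower bound, suppose that every $n$-point set in $\mathbb R^d$ has an $\varepsilon$-approximation for balls with at most $n/2$ points. By the proof of Proposition 12, every $n$-point set $Y\subset\Gamma$ then has such an approximation $Y^*$ for $\mathcal Q_q$, where $q(x')=-\|x'\|^2/2$.

Two sets with the same $Y^*$ have counts within $2\varepsilon n$ of each other in every range. This and $|Y^*|\le n/2$ are the only properties of $Y^*$ used in Lemma 8. So the proof of Proposition 11 applies with $H=\varepsilon n$, and gives $\varepsilon n\ge c\,n^\alpha\sqrt{\log n}$. For small $\varepsilon$ and a small constant $c'>0$, this inequality fails at
$$n=\big\lfloor c'\big(\varepsilon^{-2}\log(1/\varepsilon)\big)^{d/(d+1)}\big\rfloor.$$
For this $n$, some $n$-point set therefore has no $\varepsilon$-approximation with at most $n/2$ points. ∎
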